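\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\hr}{\hat r}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Harnack and Liouville theorems on orbifolds]{Harnack and Liouville theorems for conformally prescribed scalar curvature on orbifolds}
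\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete manifold or orbifold with nonnegative Ricci curvature admits a positive solution of $-\Delta u=u^{(n+2)/(n-2)}$ only if it is a flat cone. This holds in all dimensions $n\geq 3$, with no assumption on the solution, and it extends to any nonnegative subharmonic coefficient. The main step is a Harnack inequality of Schoen's type under a lower Ricci bound, with a constant depending only on $n$. In dimension $4$ it applies to every positive prescribed curvature function. As applications, we determine the weighted projective planes whose Bochner--K\"ahler class contains a torus-invariant metric of constant scalar curvature, and we exclude circle-invariant solutions on LeBrun's negative mass orbifolds.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We first fix the class of spaces to be considered.

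\begin{definition}
An $n$-dimensional \emph{Riemannian orbifold} $(X,g)$ is a connected length space which is a smooth Riemannian manifold outside a discrete set $\Sigma$. Each point of $\Sigma$ is required to have a neighborhood isometric to $(B,\tilde g)/\Gamma$, where $B\subset\RR^n$ is a ball, $\Gamma\subset{\rm O}(n)$ is a finite group acting freely off the origin, and $\tilde g$ is a smooth $\Gamma$-invariant metric. A function is \emph{smooth} if its lifts to these balls are smooth. Manifolds are the case $\Sigma=\emptyset$.
\end{definition}

Throughout, $n\geq3$ and $(X,g)$ is a complete orbifold with
\begin{align}\label{ric}
\Ric_g\geq (n-1)\kappa\, g
\end{align}
for a constant $\kappa\in\RR$. Given a smooth function $K\geq 0$, we study smooth positive solutions of
\begin{align}\label{eq}
-\Delta u+\frac{n(n-2)}{4}\kappa u=Ku^{\frac{n+2}{n-2}}.
\end{align}
When equality holds in \eqref{ric}, this says that $u^{4/(n-2)}g$ has scalar curvature $\frac{4(n-1)}{n-2}K$.

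The problem of prescribing scalar curvature on orbifolds was studied by Ju and Viaclovsky \cite{JV}. Their compactness theorem in dimension $4$ comes from a blow-up analysis, in which the limits are Euclidean and are classified by the theorem of Caffarelli--Gidas--Spruck \cite{CGS}. Their nonexistence results, like the earlier one in \cite{Via10}, come from Obata's integration by parts \cite{Oba} on a Ricci-flat asymptotically locally Euclidean (ALE) space. The first tool depends on the reflections of $\RR^n$, and the second on the behavior of the metric and the solution at infinity. We will show that a priori estimates and nonexistence both follow from \eqref{ric} alone.

\subsection{The Liouville theorem}
Our main result is the following.

\begin{theorem}\label{t:liouville}
Let $(X,g)$ be a complete Riemannian orbifold of dimension $n\geq3$ with $\Ric_g\geq0$. Let $K\geq0$ satisfy $\Delta K\geq0$, and suppose that
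\begin{align}
-\Delta u=Ku^{\frac{n+2}{n-2}}
\end{align}
has a nonconstant positive solution on $X$. Then $K$ is a positive constant, $(X,g)$ is isometric to a flat cone $\RR^n/\Gamma$, and for some $\lambda>0$,
\begin{align}\label{bubble}
u=\Big(\frac{n(n-2)}{K}\Big)^{\frac{n-2}{4}}\Big(\frac{\lambda}{\lambda^2+|x|^2}\Big)^{\frac{n-2}{2}}.
\end{align}
Here $|x|$ is the distance to the vertex, or to a suitable point if $\Gamma$ is trivial.
\end{theorem}

This is proved in Section~\ref{s:liouville}. For $X=\RR^n$ and $K=1$ it is the theorem of \cite{CGS}, which we therefore obtain without moving planes. The extension to manifolds with $\Ric\geq0$ and $K=1$ was taken up by Catino--Monticelli \cite{CM} and Fogagnolo--Malchiodi--Mazzieri \cite{FMM}. It was proved for $n=3$ in \cite{CM}, and for $n\leq5$ by Ciraolo--Farina--Polvara \cite{CFP}. In higher dimensions these works assume finite energy or a pointwise condition at infinity. To our knowledge the unrestricted statement was open for $n\geq6$, as was the statement for general subharmonic $K$.

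\begin{corollary}\label{c:flat}
Let $(X,g)$ be a complete Ricci-flat orbifold which is not a flat cone. If the scalar curvature of a conformal metric is nonnegative and $g$-subharmonic, then that metric is a constant multiple of $g$. In particular, $[g]$ contains no metric of constant positive scalar curvature, complete or not.
\end{corollary}

Thus the failure of the Yamabe problem on compactified hyperk\"ahler ALE spaces \cite[Theorem~1.3]{Via10} extends to every complete Ricci-flat space other than a flat cone, whatever its volume growth. It also persists if the solution is allowed to behave arbitrarily at infinity.

\begin{remark}
The case $K=0$ is Yau's Liouville theorem \cite{Yau}. The subcritical theorem of Gidas--Spruck \cite{GS} is also a special case. Indeed, if $-\Delta u=u^q$ with $q<\frac{n+2}{n-2}$, then $K=u^{q-(n+2)/(n-2)}$ is a negative power of a positive superharmonic function, and so is subharmonic.

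Neither the hypothesis on $g$ nor the one on $K$ can be dropped. The conformal blow-up of a closed manifold of positive Yamabe invariant is scalar-flat and carries a solution with $K=1$. On Calabi's Ricci-flat ALE space, \cite[Corollary~1.15]{JV} gives solutions for functions $K$ arbitrarily close to a constant.
\end{remark}

\subsection{Harnack inequality and energy bounds}
Theorem~\ref{t:liouville} is derived from a local estimate. We write $B_\rho$ for concentric geodesic balls.

\begin{theorem}\label{t:harnack}
Assume \eqref{ric}, and let $|\kappa|\rho^2\leq1$. Let $u$ be a positive solution of \eqref{eq} in $B_{4\rho}$, where
\begin{align}\label{Kcond}
K\geq0,\qquad \Delta K\geq-\Lambda\rho^{-2}K
\end{align}
for a constant $\Lambda\geq0$. If $n\geq5$, assume that $\Lambda=0$. Then
\begin{align}
\label{harnack}
\sup_{B_\rho}\big(K^{\frac{n-2}{2}}u\big)\cdot\inf_{B_{2\rho}}u&\leq C(1+\Lambda)^{\frac{n-2}{2}}\rho^{2-n},\\
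\label{energy}
\int_{B_\rho}K^{\frac n2}u^{\frac{2n}{n-2}}&\leq C(1+\Lambda)^{\frac{n-2}{2}}\frac{\Vol(B_\rho)}{\rho^n},
\end{align}
where $C$ depends only on $n$.
\end{theorem}

For flat metrics and constant $K$ these estimates are due to Schoen \cite{Sch}. Variable $K$ was treated by Y.Y.~Li \cite{Li} and Chen--Lin \cite{CL}, and general metrics in dimensions $3$ and $4$ by Li--Zhang \cite{LZ}. In those results the constant depends on the smooth geometry of the background and on two-sided bounds for $K$. Theorem~\ref{t:harnack} gives Schoen's inequality for Einstein metrics in every dimension. Its constant does not involve the Weyl tensor, the injectivity radius or the orbifold groups. In dimension $4$ we obtain the following.

\begin{corollary}\label{c:four}
Let $(M,g)$ be a compact $4$-orbifold with $\Ric_g=3g$. Let $\tilde g=u^2g$ have scalar curvature $6K>0$, and put $\Lambda=\max_M(-\Delta_gK/K)$. Then, for an absolute constant $C$,
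\begin{align}
\sup_M(Ku)\cdot\inf_Mu\leq C(1+\Lambda),\qquad \int_MR_{\tilde g}^2\,dV_{\tilde g}\leq C(1+\Lambda)\Vol(M,g).
\end{align}
\end{corollary}

These bounds are uniform along any sequence of such Einstein metrics, even one that collapses or develops new singular points. Theorem~\ref{t:harnack} and Corollary~\ref{c:four} are proved in Section~\ref{s:harnack}.

\begin{remark}
The condition $\Lambda=0$ for $n\geq5$ cannot be removed, because of the solutions of unbounded energy constructed by Wei--Yan \cite{WY}. For $n\geq25$ and general metrics, the Yamabe equation has no energy bound, by Gong--Li \cite{GL}.
\end{remark}

The proofs use a function $P$ of $u$ and $|\n u|$ which is constant on the solutions \eqref{bubble} and obeys a maximum principle. This is the differential form of Obata's identity. For constant $K$ it appears in \cite{Wan, CFP}, and for $K=0$ in Colding's work on Green's functions \cite{Col}. A sign condition on $\Delta K$ was already used in \cite{GS}. In \cite{CM, FMM, CFP} such identities are integrated against a cutoff function, and the resulting error terms cause the restriction on $n$.

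We use no cutoff in this step. Near a point where $P$ is almost maximal, we show that $u^{-1/(n-2)}$ resembles a distance function, so that one of its sublevel sets has a bounded component. The maximum principle on this component produces a point where $u^{-1/(n-2)}$ is twice as large and $P$ is \emph{no smaller}. Since nothing is lost, the step can be repeated through any number of scales.

\subsection{LeBrun metrics and weighted projective planes}
Variable $K$ in Theorem~\ref{t:liouville} allows us to treat some orbifolds of negative mass, on which the Ricci curvature changes sign. LeBrun's scalar-flat ALE metric \cite{LeB} on the line bundle $\cO(-\ell)\to\CP^1$ is
\begin{align}\label{leb}
g_\ell=\frac{1+\hr^2}{\ell+\hr^2}d\hr^2+(1+\hr^2)(\sigma_1^2+\sigma_2^2)+\frac{\hr^2(\ell+\hr^2)}{1+\hr^2}\sigma_3^2,
\end{align}
where $\sigma_1,\sigma_2,\sigma_3$ is a left-invariant orthonormal coframe on $S^3$. It is ${\rm U}(2)$-invariant. It is the Eguchi--Hanson metric for $\ell=2$, and has negative mass for $\ell\geq3$. In \cite[Theorem~7.3]{JV} it is shown that for $\ell\geq 2$ its conformal compactification has no ${\rm U}(2)$-invariant metric of constant scalar curvature. Invariance under the center of ${\rm U}(2)$ turns out to be enough.

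\begin{theorem}\label{t:lebrun}
For $\ell\geq2$, no metric of constant positive scalar curvature conformal to $g_\ell$ on $\cO(-\ell)$ is invariant under rotation of the fibers.
\end{theorem}

The compactification of $g_\ell$ is conformal to the Bochner--K\"ahler metric on the weighted projective plane with weights $(1,1,\ell)$; see \cite{DL}. More generally, let $a_0\leq a_1\leq a_2$ be pairwise coprime positive integers, and let $g_a$ be the Bochner--K\"ahler metric on $\CP^2_{(a_0,a_1,a_2)}$. It is invariant under the standard $2$-torus.

\begin{theorem}\label{t:wps}
The conformal class of $g_a$ contains a torus-invariant orbifold metric of constant scalar curvature if and only if $a_2<a_0+a_1$.
\end{theorem}

The cases $a_2\leq a_0+a_1$ are known \cite{Via13}. The new case is $a_2>a_0+a_1$. Theorems~\ref{t:lebrun} and \ref{t:wps} are proved in Section~\ref{s:lebrun}.

\begin{remark}
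It is asked in \cite[Remark~1.19]{JV} whether the LeBrun orbifolds with $\ell\geq3$ admit any non-symmetric solution of the Yamabe problem. Theorem~\ref{t:lebrun} is only a partial answer, since it says nothing about solutions that vary along the fiber circles.
\end{remark}

\section{Preliminaries}\label{s:prelim}

\subsection{Comparison geometry}
We will use the following standard consequences of \eqref{ric}.

\begin{lemma}\label{l:comp}
Let $x\in X$, $d=d(x,\cdot)$, and $|\kappa|r^2\leq4$. There are constants $c,C>0$, depending only on $n$, such that the following hold.
\begin{enumerate}
\item[(a)] $\Delta d^2\leq2n+n|\kappa|d^2$ in the sense of distributions.
\item[(b)] $\Vol B_s(y)\geq c\,(s/r)^n\Vol B_r(x)$ for all $y\in B_r(x)$ and $0<s\leq r$.
\item[(c)] If $f\geq0$ is smooth in $B_{2r}(x)$ and $\Delta f\leq\frac{n(n-2)}{4}\kappa f$, then
\[
\fint_{B_r(x)}f\leq C\inf_{B_r(x)}f.
\]
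\end{enumerate}
\end{lemma}

Parts (a) and (b) are the Laplacian and volume comparison theorems. Part (c) is Moser's weak Harnack inequality, which needs only volume doubling and the Poincar\'e inequality; see \cite{SC}. All of these hold on orbifolds; see \cite{Bor, GKMS}. The classical maximum principles also hold, since they can be applied in the uniformizing balls.

\begin{lemma}\label{l:lower}
Suppose that $X$ is noncompact and $\Ric_g\geq0$. Let $f>0$ be smooth and superharmonic, and let $o\in X$. Then $f\geq c_f\,d(o,\cdot)^{2-n}$ outside $B_1(o)$, for some $c_f>0$.
\end{lemma}
\begin{proof}
Put $d=d(o,\cdot)$ and $c_f=\min_{\{d=1\}}f$. By Lemma~\ref{l:comp}(a), $d^{2-n}$ is weakly subharmonic away from $o$. Hence $f\geq c_f(d^{2-n}-T^{2-n})$ on $\{1\leq d\leq T\}$. Now let $T\to\infty$.
\end{proof}

\subsection{The function \texorpdfstring{$P$}{P}}
Given a positive solution of \eqref{eq}, define
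\begin{align}\label{P}
b=u^{-\frac{1}{n-2}},\qquad w=b^2,\qquad P=|\n b|^2+\frac{K}{n(n-2)b^2}+\frac{\kappa}{4}b^2.
\end{align}
Let $S=\n^2w-\frac1n(\Delta w)g$, and let $\cL$ be the operator
\begin{align}
\cL\phi=w\Delta\phi-(n-2)\langle\n w,\n\phi\rangle=w^{n-1}\dv(u^2\n\phi).
\end{align}

\begin{lemma}\label{l:P}
The following identities hold:
\begin{align}
\label{lapw}\Delta w&=2nP-n\kappa w,\\
\label{gradP}w\n P&=\frac12S(\n w)+\frac{\n K}{n(n-2)},\\
\label{bochner}\cL P&=\frac12|S|^2+\frac12\big(\Ric-(n-1)\kappa g\big)(\n w,\n w)+\frac{\Delta K}{n(n-2)}.
\end{align}
\end{lemma}
\begin{proof}
Substituting $u=w^{-(n-2)/2}$ in \eqref{eq} gives
\[
\frac2nw\Delta w-|\n w|^2+\kappa w^2=\frac{4K}{n(n-2)}.
\]
On the other hand, by \eqref{P},
\begin{align}\label{wP}
4wP=|\n w|^2+\frac{4K}{n(n-2)}+\kappa w^2.
\end{align}
These two equations give \eqref{lapw}. Thus $\n^2w=S+(2P-\kappa w)g$, and \eqref{gradP} follows by differentiating \eqref{wP}. Commuting derivatives and using \eqref{lapw},
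\[
\dv S=\frac{n-1}{n}\n\Delta w+\Ric(\n w)=2(n-1)\n P+\big(\Ric-(n-1)\kappa g\big)(\n w).
\]
Taking the divergence of \eqref{gradP} now yields \eqref{bochner}.
\end{proof}

\begin{lemma}\label{l:super}
If $\phi$ is smooth, $\cL\phi\geq0$, and $\phi\leq M$ for a constant $M$, then $f=(M-\phi)u$ satisfies $\Delta f\leq\frac{n(n-2)}{4}\kappa f$.
\end{lemma}
\begin{proof}
We have $\Delta f=(M-\phi)\Delta u-u^{-1}\dv(u^2\n\phi)$. Now use \eqref{eq} and $K\geq0$.
\end{proof}

\subsection{Scaling}
For constants $\alpha,\beta>0$, the conditions \eqref{ric} and \eqref{eq} are preserved by
\begin{align}\label{scale}
(g,\ b,\ \kappa,\ K)\longmapsto(\alpha^2g,\ \beta b,\ \alpha^{-2}\kappa,\ \alpha^{-2}\beta^4K).
\end{align}
Under this change, $P$ is multiplied by $\alpha^{-2}\beta^2$ and $\cL$ by a positive constant. In particular, $b/\sqrt P$ scales as a length.

\section{Local analysis}\label{s:local}
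In this section we carry out the passage from one scale to the next. To cover the case $\Lambda>0$, we state it for a perturbation $Q$ of $P$. For Theorem~\ref{t:liouville}, only $Q=P$ is needed.

\begin{proposition}\label{p:step}
There are constants $A\geq1$ and $0<\e<\frac14$, depending only on $n$, with the following property. Let $x\in X$ and $M>0$. Let $u$ be a positive solution of \eqref{eq} with $K\geq0$ on an open set containing the ball
\[
B=B_{Ab(x)/\sqrt M}(x).
\]
Suppose that $Q$ is a smooth function on $B$ such that
\begin{enumerate}
\item[(i)] $|Q-P|\leq\e M$ on $B$, and $|\kappa|b(x)^2\leq\e M$;
\item[(ii)] $\cL Q\geq0$ wherever $Q>M/2$;
\item[(iii)] $Q(x)\geq M$, and $Q\leq(1+\e)M$ on $B$.
\end{enumerate}
Then there is a point $x'\in B$ with $b(x')=2b(x)$ and $Q(x')\geq Q(x)$.
\end{proposition}

\begin{proof}
By \eqref{scale} we may assume that $b(x)=1$ and $M=1$, so that $|\kappa|\leq\e$. Let $c_0=16^{-n}c$, with $c$ as in Lemma~\ref{l:comp}(b), and fix
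\[
r=\max\{8,\,64/c_0\},\qquad A=2r.
\]
Write $d=d(x,\cdot)$ and $B_s=B_s(x)$. We take $\e$ so small that $|\kappa|r^2\leq4$. The symbol $o(1)$ denotes a quantity bounded by a function of $n$ and $\e$ which tends to $0$ with $\e$.

\medskip\noindent
\emph{Step 1: a gradient bound.} By \eqref{P}, (i) and (iii), we have $|\n b|^2\leq1+2\e+\e b^2$ on $B_{2r}$. So $|\n b|\leq1+o(1)$ wherever $b\leq4r$. Along a minimizing geodesic from $x$ of length less than $2r$, the function $b$ therefore never reaches $4r$. Hence, on $B_{2r}$,
\begin{align}\label{lip}
b\leq4r,\qquad|\n b|\leq1+o(1),\qquad b\leq1+d+o(1).
\end{align}

\medskip\noindent
\emph{Step 2: $\Delta w$ is close to $2n$ on average.} Choose a smooth, convex, nondecreasing function $\chi$ which is constant on $(-\infty,\frac12]$ and satisfies $\chi(t)=t$ for $t\geq\frac34$. Put $\hat Q=\chi(Q)$. By (ii),
\begin{align}\label{Qhat}
\cL\hat Q=\chi'(Q)\cL Q+\chi''(Q)w|\n Q|^2\geq0\quad\text{on }B_{2r}.
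\end{align}
The function $f=(1+\e-\hat Q)u$ is nonnegative, and $f(x)\leq\e$. Lemmas~\ref{l:super} and \ref{l:comp}(c) give $\fint_{B_r}f\leq C\e$. Since $u\geq(4r)^{2-n}$, it follows that
\[
\fint_{B_r}(1+\e-\hat Q)=o(1).
\]
Where $Q\geq\frac34$, we have $|P-1|\leq(1+\e-\hat Q)+2\e$. Where $Q<\frac34$, we have $-o(1)\leq P\leq1$, and so $|P-1|\leq2\leq8(1+\e-\hat Q)$. Thus $\fint_{B_r}|P-1|=o(1)$, and by \eqref{lapw},
\begin{align}\label{avg}
\fint_{B_r}|\Delta w-2n|=o(1).
\end{align}

\medskip\noindent
\emph{Step 3: $b>2$ on the sphere $\{d=r/2\}$.} Let $\zeta=(r^2-d^2)_+$. Testing Lemma~\ref{l:comp}(a) against $\zeta$ and then using \eqref{avg}, we get
\[
4\fint_{B_r}d^2=-\fint_{B_r}\langle\n\zeta,\n d^2\rangle\leq2n\fint_{B_r}\zeta+o(1)\leq\fint_{B_r}\zeta\,\Delta w+o(1).
\]
Integrating by parts and using \eqref{lip},
\[
\fint_{B_r}\zeta\,\Delta w=4\fint_{B_r}d\,b\,\langle\n d,\n b\rangle\leq4\fint_{B_r}d\,b+o(1).
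\]
So the function $h=1+d-b$ satisfies
\begin{align}\label{h}
\fint_{B_r}d\,h\leq r+o(1).
\end{align}
By \eqref{lip}, we also have $h\geq-o(1)$ and $|\n h|\leq3$ on $B_r$.

Suppose that $d(y)=r/2$ and $b(y)\leq2$. On the ball $B_{r/16}(y)\subset B_r$ we then have
\[
d\geq\frac r4,\qquad h\geq\frac r2-1-\frac{3r}{16}\geq\frac r8.
\]
This ball has volume at least $c_0\Vol(B_r)$ by Lemma~\ref{l:comp}(b). Therefore
\[
\fint_{B_r}d\,h\geq\frac{c_0r^2}{32}-o(1)\geq2r-o(1),
\]
which contradicts \eqref{h} when $\e$ is small.

\medskip\noindent
\emph{Step 4: the maximum principle.} Let $\Omega$ be the component of $B_r\cap\{b<2\}$ containing $x$. By Step 3, $\Omega\subset B_{r/2}$, and so $b=2$ on $\p\Omega$. If $\p\Omega$ were empty, then $X=\Omega=B_r$ would be compact and $\int_{B_r}\Delta w=0$, contrary to \eqref{avg}. By \eqref{Qhat} and the maximum principle, there is a point $x'\in\p\Omega$ with $\hat Q(x')\geq\hat Q(x)\geq1$. Since $\hat Q=Q$ wherever $\hat Q\geq1$, this point has the required properties.
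\end{proof}

Suppose that Proposition~\ref{p:step} is applied repeatedly, starting from a point $x_0$, with the same $Q$ and $M$. The resulting points satisfy
\begin{align}\label{chain}
b(x_j)=2^jb(x_0),\qquad Q(x_j)\geq M,\qquad d(x_0,x_j)\leq\frac{A}{\sqrt M}\sum_{i<j}b(x_i)\leq\frac{A\,b(x_j)}{\sqrt M}.
\end{align}

\section{The Harnack inequality}\label{s:harnack}
Theorem~\ref{t:harnack} is a consequence of the following gradient estimate.

\begin{proposition}\label{p:grad}
Under the hypotheses of Theorem~\ref{t:harnack},
\begin{align}
\sup_{B_\rho}P\leq C(n)(1+\Lambda)\rho^{-2}\sup_{B_{2\rho}}b^2.
\end{align}
\end{proposition}

\begin{proof}
By \eqref{scale} we may assume that $\rho=1$ and $\sup_{B_2}b=1$. Then $|\kappa|\leq1$ and $\Delta K\geq-\Lambda K$. Define
\[
Q=P+\Lambda(w+w^2),
\]
so that $0\leq Q-P\leq2\Lambda$ on $B_2$. We claim that
\begin{align}\label{LQ}
\cL Q\geq0\quad\text{on }B_2\cap\{P\geq1\}.
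\end{align}
If $\Lambda=0$, this follows from \eqref{bochner}. Otherwise $n\leq4$, and \eqref{lapw} and \eqref{wP} give
\begin{align*}
\cL w&=\frac{4-n}{2}|\n w|^2+\frac{2K}{n-2}-\frac n2\kappa w^2\geq\frac{2K}{n-2}-2w^2,\\
\cL w^2&=2w\,\cL w+2w|\n w|^2\geq2w\Big(|\n w|^2+\frac{2K}{n-2}\Big)-4w^3\geq8w^2P-6w^2.
\end{align*}
Since $\cL P\geq-\Lambda K/(n(n-2))$, we obtain $\cL Q\geq8\Lambda w^2(P-1)$. This proves \eqref{LQ}.

Let $A$ and $\e$ be as in Proposition~\ref{p:step}, and fix $N=N(n)\geq2/\e$ so large that
\[
\frac{2A}{\sqrt N}\sum_{i\geq0}(1+\e)^{-i/2}\leq1.
\]
It suffices to show that $Q\leq N(1+\Lambda)$ on $B_1$. Suppose that $Q(y_0)>N(1+\Lambda)$ for some $y_0\in B_1$.

We first select a point at which $Q$ is almost maximal, by the usual doubling argument \cite{PQS}. Put $s(y)=2A/\sqrt{Q(y)}$. Given $y_i$, choose $y_{i+1}\in B_{s(y_i)}(y_i)$ with $Q(y_{i+1})>(1+\e)Q(y_i)$, if such a point exists. By the choice of $N$, all of these balls lie in $B_2$. As $Q$ is bounded on $B_2$, the process stops. So there is a point $x_0$ such that
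\[
M:=Q(x_0)>N(1+\Lambda),\qquad Q\leq(1+\e)M\quad\text{on }B':=B_{2A/\sqrt M}(x_0)\subset B_2.
\]
On $B'$ we have $|Q-P|\leq2\Lambda\leq\e M$ and $|\kappa|b^2\leq1\leq\e M$. Moreover, $Q>M/2$ implies $P\geq1$, so \eqref{LQ} gives hypothesis (ii) of Proposition~\ref{p:step}.

Now suppose that $x_j\in B'$ satisfies \eqref{chain}. Since $b(x_j)\leq1$, the ball of radius $Ab(x_j)/\sqrt M$ about $x_j$ lies in $B'$. Proposition~\ref{p:step} therefore applies at $x_j$, and gives a point $x_{j+1}\in B'$ satisfying \eqref{chain}. By induction, $2^jb(x_0)=b(x_j)\leq1$ for every $j$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:harnack}]
By \eqref{P} and Proposition~\ref{p:grad}, on $B_\rho$ we have
\[
Ku^{\frac{2}{n-2}}\leq C(1+\Lambda)\rho^{-2}\Big(\inf_{B_{2\rho}}u\Big)^{-\frac{2}{n-2}},
\]
which is \eqref{harnack}.

Next, let $d$ be the distance to the center of $B_\rho$. Let $\zeta=\psi(d^2/\rho^2)$, where $\psi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[3,\infty)$. By Lemma~\ref{l:comp}(a), $\Delta\zeta\geq-C\rho^{-2}$ weakly. Multiplying \eqref{eq} by $\zeta$, and using parts (b) and (c) of Lemma~\ref{l:comp} with $r=2\rho$, we find
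\[
\int_{B_\rho}Ku^{\frac{n+2}{n-2}}\leq C\rho^{-2}\int_{B_{2\rho}}u\leq C\rho^{-2}\Vol(B_\rho)\inf_{B_{2\rho}}u.
\]
Combining this with \eqref{harnack} gives \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:four}]
The function $u$ solves \eqref{eq} with $n=4$ and $\kappa=1$. Also $\Lambda\geq0$, as one sees at a maximum point of $K$. The first inequality follows from \eqref{harnack} with $\rho=1$. For the second, sum \eqref{energy} over the unit balls centered at the points of a maximal $1$-separated set. These balls cover $M$, and the concentric balls of radius $\frac12$ are disjoint. So their total volume is at most $C\Vol(M,g)$, by Lemma~\ref{l:comp}(b).
\end{proof}

\section{The Liouville theorem}\label{s:liouville}

\begin{proof}[Proof of Theorem~\ref{t:liouville}]
We take $\kappa=0$. Since $u$ is superharmonic and nonconstant, $X$ is noncompact. Fix $o\in X$ and put $d=d(o,\cdot)$. By Lemma~\ref{l:lower}, $b\leq C(1+d)$. Letting $\rho\to\infty$ in Proposition~\ref{p:grad} shows that $P$ is bounded. Let $P_*=\sup_XP$, which is positive because $b$ is nonconstant.

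We claim that $P\equiv P_*$. Suppose not. By \eqref{bochner} and Lemma~\ref{l:super}, the function $f=(P_*-P)u$ is nonnegative and superharmonic, hence positive. By Lemma~\ref{l:lower},
\begin{align}\label{gap}
P_*-P=f\,b^{n-2}\geq c_f\Big(\frac bd\Big)^{n-2}\quad\text{outside }B_1(o).
\end{align}
Let $0<\delta<\frac12$ be so small that $(1+\e)(1-\delta)\geq1$, and put $M=(1-\delta)P_*$. Proposition~\ref{p:step} applies with $Q=P$ at every point where $P\geq M$. Starting from one such point, we obtain an infinite sequence $x_j$ satisfying \eqref{chain}. Since $b(x_j)\to\infty$, we have $d(x_j)\to\infty$, and \eqref{chain} gives
\[
\liminf_{j\to\infty}\frac{b(x_j)}{d(x_j)}\geq\frac{\sqrt M}{A}\geq\frac{\sqrt{P_*/2}}{A}.
\]
Evaluating \eqref{gap} at $x_j$, we conclude that
\[
\delta P_*\geq c_f\Big(\frac{P_*}{2A^2}\Big)^{\frac{n-2}{2}}.
\]
The right side is positive and independent of $\delta$, so this fails for small $\delta$. The claim follows.

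Now \eqref{bochner} gives $S=0$, and then \eqref{gradP} shows that $K$ is constant. By \eqref{lapw},
\[
\n^2w=2P_*\,g.
\]
The rest is the classical argument of Tashiro \cite{Tas}. The vector field $\n w$ has linear growth, so it generates a global flow $\Phi_t$, and $\Phi_t^*g=e^{4P_*t}g$. For $t<0$, the map $\Phi_t$ is a contraction of the complete space $X$. Hence the flow has a unique fixed point $q$, and $\Phi_t(x)\to q$ as $t\to-\infty$ for every $x$. Since
\[
|{\rm Rm}|(x)=e^{4P_*t}|{\rm Rm}|(\Phi_t(x))\longrightarrow0,
\]
the metric is flat. The exponential map at $q$ is an isometry from a small ball in $\RR^n/\Gamma$ onto its image, where $\Gamma$ is the orbifold group of $q$. It intertwines dilations with the homotheties $\Phi_t$, so it is a global isometry.

Finally, $\n w(q)=0$, and so $w=P_*|x|^2+w(q)$. Evaluating \eqref{P} at $q$ gives $K=n(n-2)P_*w(q)>0$. This is \eqref{bubble}, with $\lambda^2=w(q)/P_*$.
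\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:flat}]
Write the conformal metric as $\tilde g=u^{4/(n-2)}g$, and apply Theorem~\ref{t:liouville} with $K=\frac{n-2}{4(n-1)}R_{\tilde g}$.
\end{proof}

\section{LeBrun metrics and weighted projective planes}\label{s:lebrun}
In both proofs below, an invariant solution is transplanted to a Ricci-flat space, where it solves the equation for a variable function $K$. For functions of one variable, this device is taken from \cite[Section~7]{JV}. The additional observation here is that the resulting $K$ is subharmonic. On $[0,\infty)\times S^2$, with $y$ denoting the first coordinate, define
\begin{align}
\cD=\p_y\big(y(1+y)\p_y\big)+\Delta_{S^2}.
\end{align}

\begin{proof}[Proof of Theorem~\ref{t:lebrun}]
Put $y=\hr^2/\ell$ in \eqref{leb}. By Whitney's theorem on even functions, the smooth functions on $\cO(-\ell)$ that are invariant under rotation of the fibers are exactly the smooth functions on $[0,\infty)\times S^2$. Since $\sigma_1^2+\sigma_2^2=\frac14g_{S^2}$, on such functions
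\[
\Delta_{g_\ell}=\frac{4}{1+\ell y}\,\cD.
\]
Suppose that $v>0$ is invariant and $v^2g_\ell$ has constant positive scalar curvature. After multiplying $v$ by a constant, $-\Delta_{g_\ell}v=v^3$. Regarded as a function on $\cO(-2)$, it satisfies
\[
-\Delta_{g_2}v=Kv^3,\qquad K=\frac{1+\ell y}{1+2y}>0.
\]
A direct computation gives
\[
\cD K=\frac{\ell-2}{(1+2y)^3}\geq0.
\]
The Eguchi--Hanson metric $g_2$ is complete, Ricci-flat and not flat. This contradicts Theorem~\ref{t:liouville}.
\end{proof}

For Theorem~\ref{t:wps} we need two facts. Let $\theta_0$ be the standard contact form on $S^5\subset\mathbb C^3$, and let
\[
H=a_0|z_0|^2+a_1|z_1|^2+a_2|z_2|^2.
\]
First, the Reeb field of $\theta_0/H$ generates the weighted circle action, and its Levi form descends to $g_a$; see \cite{DG}. We normalize so that $g_{(1,1,1)}$ has scalar curvature $24$. Second, in dimension $5$ the CR Yamabe operator satisfies $L_{\phi\theta}u=\phi^{-2}L_\theta(\phi u)$; see \cite{JL}. On functions invariant under a Sasakian Reeb field, it reduces (up to a fixed constant factor) to the operator $-\Delta+\frac16R$ of the transverse K\"ahler metric.

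It follows that if $U$ is a function on $S^5$ depending only on $|z_0|,|z_1|,|z_2|$, then
\[
\Big(-\Delta_{g_a}+\frac16R_{g_a}\Big)(HU)=H^2(-\Delta_{S^5}+4)U.
\]
Extend $U$ to be homogeneous of degree $-2$. Then $(HU)^2g_a$ has constant scalar curvature $6\mu$ if and only if
\begin{align}\label{amb}
-\Delta_{\RR^6}U=\mu HU^3.
\end{align}
If $U>0$, then integration over $S^5$ shows that $\mu>0$.

\begin{proof}[Proof of Theorem~\ref{t:wps}]
Suppose first that $a_2<a_0+a_1$. Then the numbers $t_j=\frac12(a_0+a_1+a_2)-a_j$ are all positive, and one checks that
\[
U=\Big(\sum_ja_jt_j|z_j|^2\Big)^{-1}
\]
solves \eqref{amb} with $\mu=8t_0t_1t_2$.

Now suppose that $k:=a_2-a_0-a_1\geq0$, and that $U>0$ solves \eqref{amb}. We may assume that $\mu=8$. Where $\sigma:=|z_0|^2+|z_1|^2$ is positive, put
\[
v=\sigma U,\qquad y=\frac{|z_2|^2}{\sigma},\qquad\xi=1+2y,\qquad\eta=\frac{|z_0|^2-|z_1|^2}{\sigma}.
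\]
Then $v$ is a smooth function of $(\xi,\eta)\in[1,\infty)\times[-1,1]$. Viewing $\eta$ as the height function on $S^2$, we have $\Delta_{\RR^6}U=4\sigma^{-2}\cD v$. Also $2H/\sigma=N-k$, where
\[
N=a_2\xi+(a_0-a_1)\eta.
\]
Thus \eqref{amb} becomes
\begin{align}\label{toric}
-\cD v=(N-k)v^3,\qquad N-k>0.
\end{align}

Regard $(\xi,\eta)$ as prolate spheroidal coordinates on $\RR^3$, so that $r_\pm=\xi\pm\eta$ are the distances to two points at distance $2$ from each other. On axially symmetric functions, $\cD=r_+r_-\Delta_{\RR^3}$. Moreover,
\[
N=m_+r_++m_-r_-,\qquad 2m_\pm=a_2\pm(a_0-a_1)\in\mathbb N^*.
\]
Let $(X,g)$ be the Gibbons--Hawking space \cite{GH} with potential
\[
V=\frac{N}{r_+r_-}=\frac{m_+}{r_-}+\frac{m_-}{r_+}.
\]
This is a complete Ricci-flat orbifold, with isolated singular points of orders $2m_\pm$ over the two centers. It has $b_2=1$, so it is not a flat cone. The functions $r_\pm$ are smooth on $X$, and hence so is $v$. On functions pulled back from $\RR^3$ we have $\Delta_g=V^{-1}\Delta_{\RR^3}$. So \eqref{toric} reads
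\[
-\Delta_gv=Kv^3,\qquad K=1-\frac kN>0.
\]
Away from the two centers, the Cauchy--Schwarz inequality gives
\[
N\Delta_{\RR^3}N=2(m_+r_++m_-r_-)\Big(\frac{m_+}{r_+}+\frac{m_-}{r_-}\Big)\geq2(m_++m_-)^2\geq2|\n N|^2.
\]
Therefore $1/N$ is superharmonic there, and by continuity $\Delta_gK\geq0$ on all of $X$. This contradicts Theorem~\ref{t:liouville}.
\end{proof}

\end{document}
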